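# Yau's finite-dimensionality conjecture for ancient super Ricci flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every complete $n$-dimensional ancient super Ricci flow, the solutions of the heat equation with polynomial growth of degree $d$ form a space of dimension at most $e^{4\sqrt{nd}}$. No curvature bound, noncollapsing or volume doubling is assumed. In particular, Yau's finite-dimensionality conjecture holds under $\mathrm{Ric}+\nabla^2f\ge0$ with no condition on $f$. The order $\sqrt{nd}$ of the exponent is optimal. For Ricci flows with Ricci curvature bounded below on compact time intervals, the bound improves to $18^n(1+d/n)^n$, which has the Euclidean order. We also find the sharp growth condition in the Kunikawa–Sakurai Liouville theorem for harmonic map heat flow into positively curved targets.

## 1. Introduction

### Setting

Let $M^n$ be a connected manifold. An *ancient super Ricci flow* is a smooth family of complete metrics $g_t$ and vector fields $X_t$, $t\le0$, such that
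$$\mathcal R:=\tfrac12\partial_tg+\mathrm{Ric}+\tfrac12\mathcal L_Xg\ge0 .$$
The usual definition is the case $X=0$. If $X$ generates a global flow, pulling back by it reduces to that case. Put $\Box=\partial_t-\Delta+X$, where $\Delta$ always denotes the unweighted Laplacian of $g_t$.

Let $P_{t,s}$ be the minimal heat propagator of $\Box$. Fix $x_0\in M$ and define the conjugate heat kernel measures by $\nu_t(\phi)=P_{0,t}\phi(x_0)$. For $d\ge0$ set
$$\mathcal P_d=\{u\in C^\infty(M\times(-\infty,0)):\ \Box u=0,\ \ \nu_t(u^2)\le C_u(1+|t|)^d\}.$$
By Lemma 9 below, this space contains the spaces defined by the usual pointwise growth conditions.

For a static pair $(g,X)$, let $\mathcal H_d$ be the space of solutions of $\Delta u=Xu$ with $|u|\le C_u(1+r)^d$, where $r$ is the distance from $x_0$.

Write $h=-\frac12\partial_tg$ and $H=\operatorname{tr}h$. Müller's quantity [Mü] is
$$\mathcal D(V)=\partial_tH-\Delta H-2|h|^2+4\operatorname{div}h(V)-2\langle\nabla H,V\rangle+2(\mathrm{Ric}-h)(V,V).$$
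We say that the flow is *of Perelman type* if $X=0$, $\mathcal D\ge0$, $H\ge0$, and the following holds.

**(E)** On each compact time interval there is a continuous proper function $\varrho\ge0$ with $|\nabla\varrho|\le C$ and $(\partial_t+\Delta)\varrho\le C$ outside a compact set, in the barrier sense.

We check in Section 4 that this class contains:

- static manifolds with $\mathrm{Ric}\ge0$, and all flows in the Liouville theorems of [KS1, KS2];
- complete ancient Ricci flows with Ricci curvature bounded below on compact time intervals;
- the flows of all complete steady and shrinking gradient Ricci solitons.

### Previous results

For static manifolds with $\mathrm{Ric}\ge0$ and $X=0$, Yau conjectured that $\dim\mathcal H_d<\infty$. Colding and Minicozzi proved this [CM1], and the optimal order is $d^{n-1}$ [CM2, Li]. Lin and Zhang [LZ] proved finite dimensionality for ancient solutions of the heat equation. Colding and Minicozzi [CM3] then obtained the optimal order $d^n$. These proofs use volume doubling.

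Under $\mathrm{Ric}_f:=\mathrm{Ric}+\nabla^2f\ge0$, weighted volume doubling fails. Brighton [Br] proved that bounded $f$-harmonic functions are constant. Munteanu and Wang [MW] proved $\dim\mathcal H_d<\infty$ when $f$ is bounded. Law [La] computed $\dim \mathcal H_d$ on asymptotically paraboloidal spaces, such as the Bryant soliton.

For evolving metrics, Guo, Philipowski and Thalmaier [GPT] proved a Liouville theorem for positive solutions under an entropy condition. Kunikawa and Sakurai [KS1] proved that solutions of sublinear growth are constant. They assumed $\mathcal D\ge0$, $H\ge0$, a lower bound on $h$, and a trace Harnack inequality. In [KS2] they extended this to harmonic map heat flow. On shrinking solitons, finite dimensionality follows by separation of variables [HO].

I know of no earlier finite-dimensionality theorem for general ancient Ricci flows, or for $\mathrm{Ric}_f\ge0$ with unrestricted $f$.

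### New results

**Theorem 1.** *On every ancient super Ricci flow,*
$$\dim\mathcal P_d\le e^{4\sqrt{nd}}.$$
*If the flow is of Perelman type, then*
$$\dim\mathcal P_d\le18^n(1+d/n)^n.$$

On $\mathbb R^n$, the caloric polynomials of degree at most $d\in\mathbb N$ have dimension $\binom{n+d}{n}\ge(1+d/n)^n$. So the second bound is sharp up to the factor $18^n$.

**Theorem 2.** *Let $(M^n,g)$ be complete with $\mathrm{Ric}+\frac12\mathcal L_Xg\ge0$.*

*(a) We have $\dim\mathcal H_d\le e^{4\sqrt{2nd}}$.*

*(b) On a steady gradient Ricci soliton with $X=\nabla f$, we have $\dim\mathcal H_d\le18^n(1+2d/n)^n$.*

*(c) There is a universal $c>0$ such that, whenever $d\ge n\ge5$, some complete $(M^n,g,f)$ with $\mathrm{Ric}_f\ge0$ and bounded $X=\nabla f$ has $\dim\mathcal H_d\ge e^{c\sqrt{nd}}$.*

We will see that $\mathcal H_d\subset\mathcal P_{2d}$. After pulling back by the flow of $\nabla f$, part (c) therefore shows that the exponent $\sqrt{nd}$ in Theorem 1 is optimal even when $X=0$.

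The upper bounds follow from a spectral estimate. Let $0=\lambda_1(t)\le\lambda_2(t)\le\cdots$ be the min–max values of $\nu_t(|\nabla\phi|^2)/\nu_t(\phi^2)$. The Poincaré inequality of Hein and Naber [HN] bounds $\lambda_2(t)$. We bound the whole spectrum.

**Theorem 3.** *On every ancient super Ricci flow, for all $t<0$ and $s>0$,*
$$\sum_je^{-2s|t|\lambda_j(t)}\le e^{4n/s}.$$
*If the flow is of Perelman type, the sum is at most $(4\sqrt e)^n(1-e^{-s})^{-n}$.*

**Corollary 4.** *If $(M^n,g,f)$ is complete and $\mathrm{Ric}_f\ge\kappa g$ with $\kappa>0$, then the eigenvalues of $-\Delta_f$ satisfy*
$$\lambda_k\ge\frac{\kappa}{16n}(\log k)^2 .$$
*The order $(\log k)^2$ is optimal for every $n\ge2$. If $\mathrm{Ric}_f=\frac12g$, then $\#\{k:\lambda_k\le d/2\}\le18^n(1+d/n)^n$.*

E. Milman [Mi] asked whether such spectra dominate the Gaussian spectrum, which grows like $k^{1/n}$, and conjectured this for $M\cong\mathbb R^n$. Aryan [Ar] and Dudarov–Mikulincer [DM] recently gave counterexamples. The latter has $n=2$ and $\lambda_k\asymp k^{1/2}(\log k)^{-1/4}$. Corollary 4 identifies the correct universal order.

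Our last result sharpens the Liouville theorem of [KS2] for positively curved targets.

**Theorem 5.** *Let $n\ge2$. Let $N$ be complete with $\sec\le1$, and suppose $B=B_{\pi/2}(y_0)$ does not meet the cut locus of $y_0$. Let $u:M\times(-\infty,0]\to B$ solve $\partial_tu=\operatorname{tr}\nabla du-du(X)$ along an ancient super Ricci flow. Put $v=1/\cos d_N(y_0,u)$. If $\|v\|_{L^{4n-4}(\nu_t)}$ is locally bounded on $(-\infty,0]$ and*
$$\|v\|_{L^{4n-4}(\nu_t)}=o\big(|t|^{\frac n{2(n-1)}}\big)\qquad(t\to-\infty),$$
*then $u$ is constant. For every $n\ge2$, this fails if $o$ is replaced by $O$.*

Let $\mathfrak d=\sqrt{4|t|\ell}$, where $\ell$ is the reduced distance. In the setting of [KS2], Theorem 5 replaces their condition $v=o((\mathfrak d+\sqrt{|t|})^{1/2})$ by the sharp condition
$$v=o\big((\mathfrak d+\sqrt{|t|})^{n/(n-1)}\big).$$
For harmonic maps under $\mathrm{Ric}\ge0$, it improves their $o(r)$ to $o(r^{n/(n-1)})$. We do not claim sharpness in this stationary case.

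### Method

The entropy of a function with respect to $\nu_t$ is linear in the function, up to an error controlled by the square root of its Fisher information. The linear part cancels in a *mutual information*. Applying the resulting inequality to the square of a heat kernel gives a differential inequality for the heat trace. Volumes of balls never enter.

## 2. Preliminaries

The facts in this section are essentially known; compare [KP, HN]. We include proofs because we assume no curvature bounds.

**Lemma 6.** *On each compact time interval there are compactly supported Lipschitz functions $0\le\eta_R\le1$, increasing to $1$ as $R\to\infty$, with*
$$|\nabla\eta_R|\le C/R,\qquad\Box\eta_R\le C/R$$
*in the sense of distributions.*

*Proof.* Let $r=d_{g_t}(x_0,\cdot)$. Along a minimizing unit-speed $g_t$-geodesic $\gamma$ from $x_0$, we have $\partial_tr=\frac12\int\partial_tg(\dot\gamma,\dot\gamma)$. The Riccati equation gives
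$$(-\Box r)'=-|\nabla^2r|^2-\mathcal R(\dot\gamma,\dot\gamma)\le0 .$$
Hence $\Box r\ge-C$ outside a small ball around $x_0$. As in the usual Laplacian comparison, this holds across the cut locus in the barrier and distributional senses. Take $\eta_R=\chi(r/R)$, where $\chi$ is smooth and nonincreasing, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. ∎

On a given time interval, $\iint$ denotes integration against $d\nu_t\,dt$. Integrability refers to this measure.

**Lemma 7.** *Let $a<b\le0$ and $\phi\in C^2(M\times[a,b])$.*

*(a) If $\phi\ge0$, $\nu_a(\phi)<\infty$, and $\phi,|\nabla\phi|,(\Box\phi)_+$ are integrable, then*
$$\nu_b(\phi)\le\nu_a(\phi)+\iint\Box\phi .$$
*Each $\nu_t$ is a probability measure. Equality holds for bounded $\phi$ of either sign if $|\nabla\phi|$ and $\Box\phi$ are integrable.*

*(b) If $\phi^2$ is integrable and $\phi\Box\phi\le0$, then*
$$\nu_b(\phi^2)+2\iint|\nabla\phi|^2\le\nu_a(\phi^2).$$

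*(c) If $w$ is smooth and bounded with bounded gradient, then $|\nabla P_{t,a}w|\le P_{t,a}|\nabla w|$.*

*Proof.* For functions of compact spatial support, $\frac d{dt}\nu_t(\phi)=\nu_t(\Box\phi)$. For (a) and (b), respectively, integrate
$$\Box(\eta_R\phi)\le\eta_R\Box\phi+\tfrac CR(\phi+|\nabla\phi|),$$
$$\Box(\eta_R^2\phi^2)\le-(2-\delta)\eta_R^2|\nabla\phi|^2+\tfrac{C_\delta}R\phi^2 .$$
Let $R\to\infty$ and then $\delta\to0$. Taking $\phi=1$ and $b=0$ in (a) gives $\nu_a(M)=1$. For the equality statement, apply (a) to $\sup|\phi|\pm\phi$.

For (c), put $q=(\epsilon+|\nabla P_{t,a}w|^2)^{1/2}$. By (b), $q^2$ is integrable on $[a,0]$. The Bochner and Kato inequalities give $\Box q\le0$. So (b) shows that $|\nabla q|^2$ is integrable, and (a) gives $q(x_0,0)\le\nu_a(q)$. Let $\epsilon\to0$. The same argument applies at any base point and base time. ∎

Call a smooth function $w$ *regular* if $w$, $1/w$ and $|\nabla w|$ are bounded and $w>0$. Fix $\tau>0$, and write $\nu=\nu_{-\tau}$ and
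$$\operatorname{Ent}(w)=\nu(w\log w)-\nu(w)\log\nu(w),\qquad \operatorname{Fi}(w)=\nu(|\nabla w|^2/w).$$

**Lemma 8.** *Let $w$ be regular at time $-\tau$, and extend it to $[-\tau,0]$ by the heat flow. Then*
$$\operatorname{Ent}(w)=\iint\frac{|\nabla w|^2}{w}\le\tau\operatorname{Fi}(w),\tag{1}$$
$$\iint w|\Delta\log w|\le\Big(\frac{n\tau}2\,\nu(w)\operatorname{Fi}(w)\Big)^{1/2}.\tag{2}$$

*Proof.* By Lemma 7, $w$ stays regular with uniform bounds. Put $G=|\nabla w|^2/w$. Then $\Box(w\log w)=-G$, which gives the equality in (1). Bochner's formula gives
$$\Box G=-2w|\nabla^2\log w|^2-2\mathcal R(\nabla w,\nabla w)/w .$$
Since $|\nabla G|\le C(1+|\nabla^2\log w|)$, we have
$$\Box(\eta_R^2G)\le-(2-\delta)\eta_R^2w|\nabla^2\log w|^2+C_\delta/R .$$
It follows that $\nu_t(G)\le\operatorname{Fi}(w)$ and $2\iint w|\nabla^2\log w|^2\le\operatorname{Fi}(w)$. The first estimate completes (1). The second gives (2) by Cauchy–Schwarz, because $\iint w=\tau\nu(w)$ and $(\Delta\log w)^2\le n|\nabla^2\log w|^2$. ∎

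The use of the trace of the Hessian here follows the dimensional logarithmic Sobolev inequalities of Bakry and Ledoux [BL].

**Lemma 9.** *Let $\Lambda\ge1$ be continuous on $M\times(-\infty,0)$, with $\Lambda(x_0,t)\to1$ as $t\uparrow0$. Suppose $\Box\Lambda\ge-A$ and $|\nabla\Lambda|^2\le A\Lambda$ in the barrier sense. Then, for $p\ge1$,*
$$\nu_t(\Lambda^p)\le(1+pA|t|)^p.$$

*Proof.* For $t\ge a$, the hypotheses give $\Box(\Lambda+pA(t-a))^p\ge0$. A nonnegative supersolution dominates the minimal solution with any smaller compactly supported initial data. Evaluate at $x_0$ and let $t\uparrow0$. ∎

Exponents $p<1$ follow by Jensen's inequality. We use three choices of $\Lambda$.

- For any static pair $(g,X)$ with $\mathcal R\ge 0$, take $\Lambda=\sqrt{1+r^2}$, using the proof of Lemma 6. This gives $\mathcal H_d\subset\mathcal P_{2d}$.
- For static $\mathrm{Ric}\ge0$ and $X=0$, take $\Lambda=1+r^2$. Here $\mathfrak d=r$.
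- Under the hypotheses of [KS1, KS2], take $\Lambda=1+\mathfrak d^2$. Indeed, $\Box\mathfrak d^2\ge-2n$ and $|\nabla\mathfrak d|^2\le3$ in the barrier sense [KS1, Section 3].

In the last two cases, every solution with $|u|\le C(1+\mathfrak d+\sqrt{|t|})^d$ lies in $\mathcal P_d$. Likewise, $v=o((\mathfrak d+\sqrt{|t|})^\alpha)$ with $\alpha>0$ implies $\|v\|_{L^p(\nu_t)}=o(|t|^{\alpha/2})$ for every finite $p$.

## 3. The information inequality

Keep $\nu=\nu_{-\tau}$ and the metric $g_{-\tau}$. Let $\pi$ be a bounded probability density with respect to $\nu\otimes\nu$, with marginal densities $\pi_1,\pi_2$. Its mutual information is
$$I(\pi)=\int\pi(x,y)\log\frac{\pi(x,y)}{\pi_1(x)\pi_2(y)}\,d\nu(x)\,d\nu(y).$$

**Proposition 10.** *Let $\psi$ be a compactly supported Lipschitz function on $M\times M$ with $\int\psi^2d\nu\,d\nu=1$. Put $E=\int|\nabla_x\psi|^2d\nu\,d\nu$. Then*
$$I(\psi^2)\le\sqrt{8n\tau E}.\tag{3}$$
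*If the flow is of Perelman type, then*
$$I(\psi^2)\le n\log\Big(\sqrt e\,\Big(2+\frac{8\tau E}n\Big)\Big).\tag{4}$$

*Reduction.* The functional $I$ is continuous under uniform convergence of bounded densities. By approximation, uniformly and in $W^{1,2}$, we may assume that $\psi$ is smooth. We may also replace $\psi^2$ by $\pi=(\psi^2+\epsilon)/(1+\epsilon)$.

Set
$$w^y=\pi(\cdot,y),\qquad\bar w=\int w^y\,d\nu(y),\qquad J=\int\operatorname{Fi}(w^y)\,d\nu(y)\le4E .$$
The $w^y$ are regular with uniform bounds, and are constant outside a compact set. Cauchy–Schwarz gives $\operatorname{Fi}(\bar w)\le J$. Also
$$I(\pi)=\int\operatorname{Ent}(w^y)\,d\nu(y)-\operatorname{Ent}(\bar w).$$

*Proof of (3).* Extend $w^y$ and $\bar w$ by the heat flow. By linearity and interior estimates, $\Delta\bar w=\int\Delta w^y\,d\nu(y)$ at all later times. Now use the identity
$$\frac{|\nabla w|^2}w=\Delta w-w\Delta\log w$$
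in (1). The terms $\Delta w$ cancel pointwise, so
$$I(\pi)=\iint\Big(\bar w\Delta\log\bar w-\int w^y\Delta\log w^y\,d\nu(y)\Big).$$
Apply (2) and then Cauchy–Schwarz in $y$, noting that $\int\nu(w^y)d\nu(y)=1$. Each of the two terms is at most $\sqrt{n\tau J/2}$ in absolute value. Thus $I(\pi)\le\sqrt{2n\tau J}\le\sqrt{8n\tau E}$. ∎

## 4. Flows of Perelman type

### The examples

Suppose $X=0$ and $h\ge-cg$ on a time interval; this is the admissibility condition of [KS1]. Then $\partial_tr\le cr$ and $\mathrm{Ric}\ge h\ge-cg$. So (E) holds with $\varrho=e^{-ct}r$.

A complete ancient Ricci flow has $\mathcal D=0$, and $H$ is its scalar curvature $S$. This is nonnegative by [Ch]. It remains to check (E) on solitons.

On a steady soliton, $S+|\nabla f|^2$ is constant, so $\nabla f$ is bounded. Let $\Phi_t$ be its flow and $r$ the distance in the fixed soliton metric. Then $\varrho=r\circ\Phi_t$ satisfies
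$$(\partial_t+\Delta)\varrho=(\Delta_fr+2\langle\nabla f,\nabla r\rangle)\circ\Phi_t\le C.$$

On a shrinking soliton, normalize $S+|\nabla f|^2=f$ and write the flow as $g_t=(1-t)\Phi_t^*g$. As in [LW], use $b=(1-t)f\circ\Phi_t$, which is proper by [CZ]. The soliton identities give
$$|\nabla b|^2\le b,\qquad(\partial_t+\Delta)b=\tfrac n2-2(1-t)S\le\tfrac n2.$$
Take $\varrho=\sqrt{1+b}$.

### Proof of (4)

Use the backward time $\theta=-t$, and put $\Box^*=\partial_\theta-\Delta+H$. Let $K$ be the density of $\nu_{-\theta}$, so that $\Box^*K=0$. Unmarked integrals in this section use Riemannian volume. For smooth $\phi\ge0$, Lemma 6 gives
$$\frac d{d\theta}\int\eta_R\phi\ \ge\int\eta_R\Box^*\phi-\frac CR\int\phi.\tag{5}$$

For a positive solution $v=e^{-\varphi}$ of $\Box^*v=0$, define Perelman's quantities [Pe]
$$Q=2\Delta\varphi-|\nabla\varphi|^2+H,\qquad F=\int(|\nabla\varphi|^2+H)v .$$
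Let $D=\partial_\theta-\Delta+2\nabla\varphi\cdot\nabla$, so that $\Box^*(Qv)=vDQ$. From $\partial_\theta\varphi=\Delta\varphi-|\nabla\varphi|^2+H$ we get
$$D\Delta\varphi=-2|\nabla^2\varphi|^2-2\mathrm{Ric}(\nabla\varphi,\nabla\varphi)+\Delta H-2\langle h,\nabla^2\varphi\rangle-\langle2\operatorname{div}h-\nabla H,\nabla\varphi\rangle,$$
$$D|\nabla\varphi|^2=-2|\nabla^2\varphi|^2-2(\mathrm{Ric}+h)(\nabla\varphi,\nabla\varphi)+2\langle\nabla H,\nabla\varphi\rangle .$$
Therefore
$$DQ=-2|h+\nabla^2\varphi|^2-\mathcal D(\nabla\varphi)\le-\tfrac2n(H+\Delta\varphi)^2=-\tfrac1{2n}(Q+|\nabla\varphi|^2+H)^2.\tag{6}$$

**Step 1: a pointwise bound** (compare [KZ]). *Let $v$ be smooth and positive for $\theta\ge\theta_0$, and let $\sigma=\theta-\theta_0+\delta$ with $\delta\ge0$. If $\sigma Q\le2n$ at $\theta_0$, then $\sigma Q\le2n$ for all $\theta\ge\theta_0$.*

Fix a compact time interval. By (E), the cutoff $\zeta=\chi(\varrho/R)^2$ satisfies
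$$|\nabla\zeta|^2\le\epsilon\zeta,\qquad(\partial_\theta-\Delta)\zeta\le\epsilon,$$
where $\epsilon\to0$ as $R\to\infty$. Suppose the maximum of $Y=\sigma\zeta Q$ exceeds $2n$. It is then attained after $\theta_0$. Using a barrier, we may assume that $\zeta$ is smooth at the maximum point. There $\zeta\nabla Q=-Q\nabla\zeta$, and (6) gives
$$0\le\frac{DY}Q\le\zeta-\frac Y{2n}-\frac{\sigma\zeta}n|\nabla\varphi|^2+\sigma\big(3\epsilon+2\sqrt{\epsilon\zeta}\,|\nabla\varphi|\big)\le1-\frac Y{2n}+(n+3)\sigma\epsilon .$$
Letting $R\to\infty$ proves the claim.

Taking $\delta=0$ and $\theta_0\downarrow0$, we obtain $Q(K)\le2n/\theta$.

**Step 2: decay of $F$.** Integration by parts gives
$$\int\eta_R^2Qv=\int\eta_R^2(|\nabla\varphi|^2+H)v-4\int\eta_R\langle\nabla\eta_R,\nabla\varphi\rangle v .$$
Suppose $\int v=1$ and $Q$ is bounded above. Absorbing the last term shows that $F<\infty$. Letting $R\to\infty$ then shows that $Qv$ is integrable and $F=\int Qv$.

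Now let $w$ be regular and constant outside a compact set, with $\nu(w)=1$. Let $v$ be the minimal solution for $\theta\ge\tau$ with $v(\tau)=wK$. It has mass one, and
$$(\inf w)K\le v\le(\sup w)K.$$
At time $\tau$ we have $Q(v)=Q(K)$ outside a compact set. So by Step 1, $Q(v)$ and $F$ are bounded above for $\theta\ge\tau$. Another integration by parts gives
$$F(\tau)=\operatorname{Fi}(w)+\nu(wQ(K))\le F_0:=\operatorname{Fi}(w)+2n/\tau .$$

Put $\sigma=\theta-\tau+n/(2F_0)$. Since $Q=H+\Delta\varphi-\Delta v/v$, inequality (6) implies
$$\Box^*(\sigma^2Qv)\le\tfrac n2v-2\sigma\Delta v .$$
On a compact time interval, apply (5) to $(A-\sigma^2Q)v$, with $A$ large enough to make this nonnegative. Since $|\int\eta_R\Delta v|\le C\sqrt F/R$, we get
$$\sigma^2F\le\sigma(\tau)^2F_0+\tfrac n2(\theta-\tau)=\tfrac n2\sigma .$$
Hence, for $\beta>0$ and $\theta_1=(1+\beta)\tau$,
$$\int_\tau^{\theta_1}F\,d\theta\le\frac n2\log\Big(1+\beta\Big(4+\frac{2\tau}n\operatorname{Fi}(w)\Big)\Big).\tag{7}$$

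**Step 3: decay of relative entropy.** For the same $v$, we claim that
$$\int v\log\frac vK\,\Big|_{\theta_1}\le\frac{\operatorname{Ent}(w)}{1+\beta}\le\frac{\tau\operatorname{Fi}(w)}{1+\beta}.\tag{8}$$

Let $u$ be the heat flow of $u_0\in C_c^\infty(M)$, starting at $t=-\theta_1$. Put $W=e^{u/\theta}$, so that $\Box W=W(u-|\nabla u|^2)/\theta^2$. By Lemma 7, and by (1) applied to $\nu_t$,
$$\frac d{dt}\big[\theta\log\nu_t(W)\big]=\frac{\operatorname{Ent}_{\nu_t}(W)-\theta\operatorname{Fi}_{\nu_t}(W)}{\nu_t(W)}\le0 .$$
Combine this with the entropy inequality $\nu(wu/\tau)\le\operatorname{Ent}(w)+\log\nu(e^{u/\tau})$. We obtain
$$\int\frac{u_0}{\theta_1}v(\theta_1)=\frac\tau{\theta_1}\nu\Big(\frac{wu}\tau\Big)\le\frac\tau{\theta_1}\operatorname{Ent}(w)+\log\nu_{-\theta_1}(e^{u_0/\theta_1}).$$
Since $u_0$ is arbitrary, the variational formula for relative entropy gives the first inequality in (8). The second is (1).

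**Step 4: conclusion.** Use the reduction of Section 3, and put $j=2\tau J/n$. If $j=0$, then $I(\pi)=0$, so assume $j>0$.

Let $v^y$ be the solution from Step 2 for $w=w^y/\nu(w^y)$. Set
$$dm(y)=\nu(w^y)\,d\nu(y),\qquad\bar v=\int v^y\,dm,\qquad\phi=\int v^y\log\frac{v^y}{\bar v}\,dm .$$
Then $m$ is a probability measure, $0\le\phi\le CK$, and $\int\phi(\tau)=I(\pi)$. From $\Box^*(v\log v)=-|\nabla v|^2/v-Hv$ we get
$$\Box^*\phi=\frac{|\nabla\bar v|^2}{\bar v}-\int\frac{|\nabla v^y|^2}{v^y}\,dm .$$
So (5) and $H\ge0$ give
$$I(\pi)\le\int\phi(\theta_1)+\int\!\!\int_\tau^{\theta_1}F(v^y)\,d\theta\,dm(y).$$

Replacing $\bar v$ by $K$ in the definition of $\phi$ can only increase $\int\phi$, because $\int\bar v\log(\bar v/K)\ge0$. Now (7), (8) and Jensen's inequality give
$$I(\pi)\le\frac n2\Big[\frac j{1+\beta}+\log\big(1+\beta(4+j)\big)\Big].$$
With $\beta=j$, this is at most $n\log(\sqrt e\,(2+j))$. Since $j\le8\tau E/n$, inequality (4) follows. ∎

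## 5. From information to dimension

### Proof of Theorem 3

Let $\tau=|t|$. Let $\Omega\Subset M$ be a smooth connected domain, or let $\Omega=M$ if $M$ is closed. Let $p_a(x,y)$ be the symmetric Dirichlet heat kernel of the *fixed* weighted manifold $(\Omega,g_t,\nu)$, extended by zero. Define
$$Z(s)=\sum_je^{-2s\tau\lambda_j(\Omega)},\qquad z=\log Z .$$
Take $a=s\tau$ and $\psi=p_a/\sqrt Z$. The eigenfunction expansion gives $\int\psi^2d\nu\,d\nu=1$ and $2\tau E=-z'(s)$.

We claim that $z\le I(\psi^2)$. Both marginals of $\pi=\psi^2$ have density $p_{2a}(x,x)/Z$. By symmetry and Jensen's inequality, with integrals over $\Omega\times\Omega$,
$$I(\pi)-z=-2\int\pi\log\frac{p_{2a}(x,x)}{p_a(x,y)}\,d\nu\,d\nu\ \ge\ -2\log\int\frac{p_a(x,y)\,p_{2a}(x,x)}Z\,d\nu\,d\nu .$$
The right side is nonnegative because $\int p_a(x,y)\,d\nu(y)\le1$. This proves the claim.

By (3), $z\le\sqrt{-4nz'}$. If $z(s)>0$, then $z>0$ on $(0,s]$, and $(1/z)'\ge1/(4n)$ there. Hence $z(s)\le4n/s$ for every $s>0$.

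For a flow of Perelman type, (4) gives $e^{z/n}\le\sqrt e\,(2-4z'/n)$. So $y=e^{-z/n}$ satisfies $4y'+2y\ge e^{-1/2}$. Since $y>0$, integration yields
$$y(s)\ge\frac{1-e^{-s/2}}{2\sqrt e}\ge\frac{1-e^{-s}}{4\sqrt e}.$$

Finally, $C_c^\infty(M)$ is dense in $W^{1,2}(\nu)$ because $g_t$ is complete. Thus $\lambda_j(\Omega)\downarrow\lambda_j(t)$ along an exhaustion, and both bounds pass to the limit. ∎

### Proof of Theorem 1

We use a Gram determinant, in the spirit of [CM1, Li]. Let $u_1,\dots,u_k\in\mathcal P_d$ be linearly independent. Set
$$\Gamma_{ij}(\tau)=\nu_{-\tau}(u_iu_j),\qquad B_{ij}(\tau)=\nu_{-\tau}(\langle\nabla u_i,\nabla u_j\rangle).$$
Apply Lemma 7(b) to linear combinations of the $u_i$. It shows that $\Gamma$ is nondecreasing as a quadratic form, and that $\Gamma'\ge2B$ almost everywhere. The kernels of $\Gamma(\tau)$ decrease and have trivial intersection. So $\Gamma$ is positive definite for all large $\tau$.

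Write $e^{\bar z(s)}$ for the applicable bound in Theorem 3. The min–max principle and Jensen's inequality give, for almost every large $\tau$,
$$(\log\det\Gamma)'\ge2\operatorname{tr}(\Gamma^{-1}B)\ge2\sum_{j=1}^k\lambda_j(-\tau)\ge\frac k\tau\cdot\frac{\log k-\bar z(s)}s .$$
Since $\log\det\Gamma$ is monotone, this inequality may be integrated. On the other hand, the growth condition gives $\log\det\Gamma\le kd\log\tau+C$ for large $\tau$. Letting $\tau\to\infty$, we find
$$\log k\le sd+\bar z(s)\qquad\text{for all }s>0.\tag{9}$$

Let $d>0$. In general, take $s=2\sqrt{n/d}$ to get $\log k\le4\sqrt{nd}$. For Perelman type, take $e^s=1+n/d$ to get
$$k\le(4\sqrt e)^n(1+n/d)^d(1+d/n)^n\le(4e^{3/2})^n(1+d/n)^n,$$
and note that $4e^{3/2}<18$. The case $d=0$ follows by letting $d\downarrow0$. ∎

Theorem 2(a) and (b) now follow from $\mathcal H_d\subset\mathcal P_{2d}$.

### Proof of Corollary 4

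The family $g_t=(1-2\kappa t)g$, $X_t=\nabla^{g_t}f$ is an ancient super Ricci flow. Its measure $\nu_t$ is the heat kernel measure of $\Delta_f$ at time $(2\kappa)^{-1}\log(1-2\kappa t)$. As $t\to-\infty$, it converges weakly to the normalized measure $e^{-f}dg$.

Testing on fixed finite-dimensional subspaces of $C_c^\infty(M)$ gives
$$\limsup_{t\to-\infty}2|t|\lambda_j(t)\le\lambda_j/\kappa.$$
By Fatou's lemma, $\sum_je^{-s\lambda_j/\kappa}\le e^{\bar z(s)}$. Thus (9) holds with $d=\lambda_k/\kappa$. This proves both estimates, since for a shrinking soliton the flow pulls back to one of Perelman type.

For optimality, take the hyperbolic plane $\mathbb H^2$ with $f=\rho^2$, where $\rho$ is the distance from a point. Then $\mathrm{Ric}_f\ge g$. For large $R$, the ball of radius $R$ contains at least $ce^R$ disjoint unit discs. Let $\chi_i$ be congruent bump functions on these discs. The functions $\chi_ie^{f/2}$ have disjoint supports and Rayleigh quotients at most $CR^2$. Hence $\lambda_k\le C(\log k)^2$ for large $k$. For $n>2$, take a product with a Gaussian space. ∎

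## 6. Proof of Theorem 2(c)

In this section $c,C$ denote positive universal constants.

**Step 1: a closed manifold with many small eigenvalues.** Let $R\ge4$ and $\epsilon=1/(4R)$. Consider the closed hypersurface
$$\Sigma^4=\{(x,z)\in\mathbb H^2\times\mathbb R^3:\ \rho(x)^2/R^2+|z|^2/\epsilon^2=1\},\qquad f_\Sigma=\rho^2 .$$
Then $|df_\Sigma|\le2R$. Write tangent vectors as $V=(V',V'')$ according to the product.

Half the defining function has gradient of length at most $1/\epsilon$ on $\Sigma$, and Hessian at least $|V''|^2/\epsilon^2$. So the second fundamental form satisfies $\mathrm{II}(V,V)\ge|V''|^2/\epsilon$.

The space $T\Sigma\cap\mathbb R^3$ has dimension at least two. Hence at least two principal curvatures are at least $1/\epsilon$, and all are nonnegative. It follows that
$$(\operatorname{tr}\mathrm{II})\,\mathrm{II}-\mathrm{II}^2\ge\mathrm{II}/\epsilon=4R\,\mathrm{II}.$$
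The Gauss equation and the formula for a restricted Hessian give
$$\mathrm{Ric}_\Sigma(V,V)\ge-|V'|^2+4R\,\mathrm{II}(V,V),\qquad\nabla_\Sigma^2f_\Sigma(V,V)\ge2|V'|^2-2R\,\mathrm{II}(V,V).$$
Adding, we get $\mathrm{Ric}_\Sigma+\nabla_\Sigma^2f_\Sigma\ge g_\Sigma$.

The part of $\Sigma$ over $\{\rho\le R/2\}$ is uniformly bi-Lipschitz to $B_{R/2}\times S^2(\epsilon)$. The test functions $\chi_i(x)e^{f_\Sigma/2}$ from Section 5 therefore show that $-\Delta_{f_\Sigma}$ has at least $ce^{R/2}$ eigenvalues in $[0,CR^2]$.

**Step 2: a warped product.** Put $A=40R^2$ and
$$\phi(r)=(A^2+r^2)^{1/4},\qquad\omega=\frac{\phi'}\phi=\frac r{2(A^2+r^2)},\qquad b(r)=\frac12+20R^2\int_r^\infty\omega^2 .$$
Since $\int_{\mathbb R}\omega^2\le\pi/(4A)$, we have $\frac12\le b\le1$. On $M=\mathbb R\times\Sigma$ define
$$g=dr^2+\phi^2g_\Sigma,\qquad f=f_\Sigma+4\log\phi-\int_0^rb .$$
The metric is complete, $|\nabla f|$ is bounded, and
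$$\Delta_f=\partial_r^2+b\,\partial_r+\phi^{-2}\Delta_{f_\Sigma}.$$

For a $g_\Sigma$-unit vector $V$, the warped product formulas give
$$\mathrm{Ric}_f(\partial_r,\partial_r)=-b'-4\omega^2\ge16R^2\omega^2,$$
$$|\mathrm{Ric}_f(\partial_r,V)|=|\omega\,df_\Sigma(V)|\le2R|\omega|,$$
$$\mathrm{Ric}_f(V,V)\ge1-\phi^2(\omega'+b\omega)\ge1-\tfrac1{2A}-\tfrac12\ge\tfrac14 .$$
Hence $\mathrm{Ric}_f\ge0$.

**Step 3: harmonic functions.** Let $Y$ be an eigenfunction on $\Sigma$ with eigenvalue $\lambda$. The function $Y\exp\int_0^rq$ is $f$-harmonic if
$$q'=\lambda\phi^{-2}-bq-q^2 .$$
For this equation $0$ is a subsolution. The function $\bar q=4\lambda\phi^{-2}$ is a supersolution, because
$$\bar q'=-2\omega\bar q\ge-\bar q/4\ge\lambda\phi^{-2}-b\bar q-\bar q^2 .$$
Solve with $q(-i)=0$ and let $i\to\infty$ along a subsequence. This gives a solution on $\mathbb R$ with $0\le q\le\bar q$. The corresponding $f$-harmonic function lies in $\mathcal H_{4\lambda}$ and equals $Y$ at $r=0$.

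Thus $\dim\mathcal H_{CR^2}\ge ce^{R/2}$. So there is a universal $d_0$ such that, for each $d\ge d_0$, some five-dimensional example has $\dim\mathcal H_d\ge e^{c\sqrt d}$.

**Step 4: higher dimensions.** Let $j=\lfloor n/5\rfloor\ge n/9$. If $d\ge jd_0$, take the product of $\mathbb R^{n-5j}$ and $j$ copies of the example for degree $d/j$. Products of harmonic functions give
$$\dim\mathcal H_d\ge e^{cj\sqrt{d/j}}\ge e^{c\sqrt{nd}/3}.$$
If $n\le d<jd_0$, take $\mathbb R^n$. Its $2^n$ square-free monomials lie in $\mathcal H_d$, and $n\ge\sqrt{nd/d_0}$. ∎

## 7. Proof of Theorem 5

We adapt the product quantities used in the stationary case in [KS2], which go back to Ecker and Huisken.

Put $q=|du|$ and $a=(n-1)/n$. The target curvature term in the Bochner formula is at most $q^4-|u^*g_N|^2\le aq^4$. The Bochner and Kato inequalities and Hessian comparison therefore give
$$\Box q\le aq^3\quad\text{where }q>0,\qquad\Box v\le-q^2v-2|\nabla v|^2/v .$$
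For $j\ge3$ and $b>0$, with $\alpha=\nabla\log q$ and $\beta=\nabla\log v$, it follows that
$$\Box(q^jv^b)\le q^jv^b\Big[(ja-b)q^2-j(j-1)|\alpha|^2-2jb\langle\alpha,\beta\rangle-b(b+1)|\beta|^2\Big].$$
The gradient terms have nonpositive sum when $j\ge b+1$. Hence the $C^2$ functions
$$\phi=q^{2n-1}v^{2n-2},\qquad\Psi=q^{2n}v^{2n-2}$$
satisfy $\Box\phi\le-aq^2\phi$ and $\Box\Psi\le0$ everywhere. Also
$$q^2\phi^2=\Psi^2,\qquad\phi^2=(\Psi^2)^{1-\frac1{2n}}(v^{4n-4})^{\frac1{2n}}.$$

Choose $0\le\xi(t)\le1$ with $\xi(-2T)=0$, $\xi=1$ on $[-T,0]$, and $|\xi'|\le2/T$. Put $\zeta=(\xi\eta_R)^{2n}$. For $R$ large depending on $T$, Young's inequality gives
$$\begin{aligned}\Box(\zeta^2\phi^2)&\le-2a\zeta^2\Psi^2+\phi^2\big(2\zeta\Box\zeta+6|\nabla\zeta|^2\big)\\&\le-2a\zeta^2\Psi^2+C_nT^{-1}\zeta^{2-1/n}\phi^2\\&\le-a\zeta^2\Psi^2+C_nT^{-2n}v^{4n-4}.\end{aligned}$$
Integrate and let $R\to\infty$. The growth hypothesis gives
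$$\int_{-T}^0\nu_t(\Psi^2)\,dt\le C_nT^{-2n}\int_{-2T}^0\nu_t(v^{4n-4})\,dt=o(T).$$
By Lemma 7(b), $\nu_t(\Psi^2)$ is nonincreasing in $t$. It must therefore vanish identically. Thus $du=0$, and the equation gives $\partial_tu=0$.

For sharpness, take the shrinking sphere $g_t=(1-2(n-1)t)g_{S^n}$. Define a map into the open upper hemisphere of $S^{n+1}$ by
$$u(x,t)=(x\sin\rho(t),\ \cos\rho(t)),\qquad\tan\rho(t)=(1-2(n-1)t)^{\frac n{2(n-1)}} .$$
The harmonic map heat flow equation reduces to
$$\rho'=-\frac{n\sin\rho\cos\rho}{1-2(n-1)t},$$
which this $\rho$ satisfies. The map is nonconstant, and $v\sim c_n|t|^{n/(2(n-1))}$. The domain is a Ricci flow with bounded positive curvature operator, so it also satisfies all the hypotheses of [KS2]. ∎
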